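# Disc potentials of toric degenerations: an algebraic formula, positivity, and Fano complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the disc potential of the monotone Lagrangian torus attached to an arbitrary $\mathbb Q$-Gorenstein toric degeneration of a Fano manifold. Each coefficient is the length of an explicit finite scheme, and so is non-negative. Hence the torus is always non-displaceable and split-generates a summand of the Fukaya category. We evaluate the lengths for a large class of toric complete intersections. We also show that every smooth Fano complete intersection of dimension at least two in projective space contains infinitely many inequivalent monotone tori, each of which split-generates all the small components of the Fukaya category.

## 1. Introduction

We give a Fano manifold $X$ of dimension $n$ a Kähler form in the class $c_1(X)$. By Moser's theorem, the resulting symplectic manifold depends only on the deformation class of $X$. The potential of a monotone Lagrangian torus $L\subset X$ is
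$$W_L=\sum_{v\in H_1(L;\mathbb Z)} n_v\,t^v ,$$
where $n_v$ is the signed number of Maslov index two discs with boundary class $v$ through a point of $L$. We use the spin structure given by the translation-invariant framing, with signs such that the discs on the Clifford torus count $+1$ [Cho]. Quantum cohomology and the monotone Fukaya category are taken over $\mathbb C$.

### Previous results

El Alami [E1, Theorems 1.1 and 1.2] used the degeneration of a hypersurface of degree $n+1$ in $\mathbb P^{n+1}$ to a toric hypersurface to construct a monotone torus with potential
$$\frac{(1+t_1+\dots+t_n)^{n+1}}{t_1\cdots t_n}-(n+1)!.$$
He showed that it split-generates the small component of the Fukaya category, as conjectured by Sheridan [Sh]. The strongest related results known to me are the following.

* El Alami [E2] proved a formula for cyclic covers, and showed that tori split-generate the small components of every Fano *hypersurface*.
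* Diogo, Tonkonog, Vianna and Wu [DTVW, Theorems B and C] found a torus with Hori–Vafa type potential in every Fano hypersurface. They also found infinitely many monotone tori in projective spaces, quadrics, cubics and some other manifolds. See also [Vi, CHW, CKKP].
* For toric degenerations, Nishinou, Nohara and Ueda [NNU] computed the potential when the toric fibre has a small resolution. Galkin and Mikhalkin [GM] determined its *Newton polytope* in general, and the whole potential when the toric fibre is terminal. Sanda [Sa2] has announced related results, of which I have not seen a full account.
* For del Pezzo surfaces there are wall-crossing and tropical formulas [PT, VW].

### New results

A **toric degeneration** is a flat projective morphism $\pi:\mathcal X\to C$ to a smooth pointed curve $(C,0)$ such that $X_0$ is a normal toric variety, the other fibres are smooth, and $-K_{\mathcal X}$ is $\mathbb Q$-Cartier and $\pi$-ample. We shrink $C$ freely, and we let $s$ be a local parameter at $0$.

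Let $P\subset\mathbb R^n$ be the convex hull of the primitive ray generators of the fan of $X_0$, and put $P^\circ=\{m:\langle m,P\rangle\ge-1\}$. Fix $k$ such that $-kK_{\mathcal X}$ is Cartier and $\pi$-very ample, and such that $E=kP^\circ\cap\mathbb Z^n$ contains the vectors $\pm e_1,\dots,\pm e_n$.

Let $y_1,\dots,y_n$ be the coordinates on the open orbit of $X_0$, and let $\vartheta_0=(d\log y_1\wedge\dots\wedge d\log y_n)^{-1}$. By Lemma 1 below we can choose extensions to $\mathcal X$:
$$\vartheta\in H^0(-K_{\mathcal X})\ \text{ of }\ \vartheta_0,\qquad \theta_m\in H^0(-kK_{\mathcal X})\ \text{ of }\ y^m\vartheta_0^k\quad(m\in E),$$
with $\theta_0=\vartheta^k$. The $\theta_m$ embed the fibres near $X_0$ in projective space.

Put $f_m=\theta_m/\vartheta^k$, and extend the coordinates by $y_i=f_{e_i}$. Let
$$U=\{y\in(\mathbb C^*)^n:\ |\log|y_i||<1\text{ for all }i\}.$$
The map $\pi$ is smooth along the open orbit. So for small $s$ the coordinates $y$ identify an open set $U_s\subset X_s$, close to $U\subset X_0$, with $U$. On it we have, uniformly with all derivatives,
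$$f_m(y,s)=y^m(1+O(s)),\qquad \vartheta^{-1}=(1+O(s))\,d\log y_1\wedge\dots\wedge d\log y_n. \tag{1}$$
Define
$$L_s=\{|y_1|=\dots=|y_n|=1\}\subset U_s,\qquad H_1(L_s;\mathbb Z)=\mathbb Z^n .$$

For $v\in P\cap\mathbb Z^n$, let $B_v$ be the space of tuples $p=(p_1,\dots,p_n)$ of monic polynomials in $z$, with $\deg p_i=k+v_i$ and all roots in $|z|<1/(100k)$. Let $Z_v(s)\subset B_v$ be the closed analytic subspace defined by
$$\oint_{|z|=1}z^{k+j}f_m\big(z^{-k}p(z),s\big)\,dz=0\qquad(m\in E,\ j\ge0). \tag{2}$$
These equations say that each $z^kf_m(z^{-k}p(z),s)$ extends holomorphically to the unit disc.

**Theorem A.** *For any toric degeneration and all small $s\ne0$, the torus $L_s$ is monotone Lagrangian for a Kähler form in $c_1(X_s)$. The spaces $Z_v(s)$ with $v\neq0$ are finite, and*
$$W_{L_s}=\sum_{0\ne v\in P\cap\mathbb Z^n}\operatorname{length}Z_v(s)\cdot t^v .$$
*In particular, all coefficients are non-negative. The vertices of $P$ have coefficient $1$.*

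The statement about the Newton polytope is due to [GM]. The new content is the formula for all the coefficients, and the positivity that it gives.

**Theorem B.** *Let $L\subset X$ be a torus from Theorem A, and let $r\geq 1$ divide $c_1(X)$. There is a real number $T>0$ such that, for each $r$-th root of unity $\lambda$, the potential $W_L$ has a nondegenerate critical point $\rho_\lambda$ with value $\lambda T$. The brane $(L,\rho_\lambda)$ split-generates the summand of the Fukaya category belonging to a factor $\mathbb C$ of $QH^*(X)$, on which $c_1$ acts by $\lambda T$. In particular, $L$ is non-displaceable.*

For the explicit formula, partition a finite set as $I=S_0\sqcup\dots\sqcup S_c$ with nonempty parts, and put $\Pi_j=\prod_{i\in S_j}x_i$. We assume given:

* for each $j\ge1$, a monomial $x^{a_j}$ in the variables indexed by $S_0\cup\dots\cup S_{j-1}$;
* a subtorus $G\subset(\mathbb C^*)^I$ with $\mathbb C[x]^G=\mathbb C$;
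* for each $j\geq1$, a polynomial $Q_j$ such that $Q_j$, $\Pi_j$ and $x^{a_j}$ have the same $G$-weight.

Let $\kappa$ be the weight of $\Pi_0$, and let $\Omega\subset\mathbb C^I$ be the $\kappa$-semistable locus. Assume that $\{Q_1=\dots=Q_c=0\}\cap\Omega$ is cut out transversally and that $G$ acts freely on it. Its quotient $X$, assumed of positive dimension, is a Fano manifold by adjunction.

Let $\widehat T\subset(\mathbb C^*)^I$ be the subtorus defined by $\Pi_j=x^{a_j}$ for $j\ge1$. Write $|w|_j=\sum_{i\in S_j}w_i$. Call $w\in\mathbb Z_{\ge0}^I$ **admissible** if $|w|_0=1$ and $|w|_j=a_j\cdot w$ for $j\ge1$. There are finitely many such $w$. Each is a cocharacter of $\widehat T$, and we write $\bar w$ for the induced cocharacter of $\widehat T/G$.

**Theorem C.** *The manifold $X$ has a toric degeneration whose torus has potential*
$$W=\sum_{w\text{ admissible},\ \bar w\ne0}\ \frac{|w|_1!\cdots|w|_c!}{\prod_{i\in I}w_i!}\;t^{\bar w}.$$

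For example, let $G=\mathbb C^*$ act with positive weights $\alpha_i$. Suppose that $0\in S_0$ and $\alpha_0=1$. Put $d_j=\sum_{i\in S_j}\alpha_i$ and $x^{a_j}=x_0^{d_j}$. Let $S_0'=S_0\setminus\{0\}$, and for $j\geq1$ let $S_j'$ be $S_j$ with one element removed. The integers $w_i-\alpha_iw_0$, for $i\in I'=\bigcup_j S'_j$, are coordinates for $\bar w$. Theorem C becomes
$$W=\frac{\prod_{j=1}^c\big(1+\sum_{i\in S_j'}t_i\big)^{d_j}}{\prod_{i\in I'}t_i^{\alpha_i}}+\sum_{i\in S'_0}t_i-\delta, \tag{3}$$
where $\delta$ is the constant that cancels the constant term. Up to this shift, (3) is the Givental–Hori–Vafa mirror in Przyjalkowski's form [Pr].

Taking all $\alpha_i=1$ covers **every smooth Fano complete intersection in projective space**. In that case $r=|S_0|$ satisfies $-K_X=\mathcal O(r)$. We have $\delta=\prod d_j!$ if $r=1$, and $\delta=0$ otherwise. The case $c=r=1$ is the formula of [E1]. The *small components* of the Fukaya category are the summands belonging to the following eigenvalues of $c_1\star$:
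$$\lambda\, r\Big(\prod_j d_j^{d_j}\Big)^{1/r}-\delta,\qquad\lambda^r=1. \tag{4}$$

**Theorem D.** *Every smooth Fano complete intersection of dimension $n\ge2$ in projective space contains infinitely many monotone Lagrangian tori, no two of which are related by a symplectomorphism. Each of them, with suitable local systems, split-generates every small component.*

We make no claim about the big component, or about the mirror symmetry statement for the singular fibre in [E1].

The idea of Theorem A is to deform the Lagrangian boundary condition, through non-local Fredholm boundary conditions, to a complex one. Every solution then counts positively. The reduction to monic polynomials is inspired by Drinfeld's finite-dimensional models of arc spaces [Dr].

## 2. The monotone torus

**Lemma 1.** *Let $\mathcal X\to C$ be flat and projective, with $X_0$ normal and toric, and with $-K_{\mathcal X}$ $\mathbb Q$-Cartier and relatively ample. After shrinking $C$ to an affine neighbourhood of $0$, the following holds. If $H$ is a Weil divisor that is $\mathbb Q$-linearly equivalent to a non-negative multiple of $-K_{\mathcal X}$, then*
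$$H^0(\mathcal X,H)/sH^0(\mathcal X,H)=H^0(X_0,H|_{X_0}).$$

*Proof.* The $\mathbb Q$-Gorenstein toric variety $X_0$ is klt. By inversion of adjunction [KM, Theorem 5.50], $\mathcal X$ is klt after shrinking $C$. Thus $\mathcal O(H)$ is Cohen–Macaulay [KM, Corollary 5.25]. Its restriction to $X_0$ is therefore $S_2$, and so equals the divisorial sheaf $\mathcal O(H|_{X_0})$. Finally, $H^1(\mathcal X,H)=0$ by Kawamata–Viehweg vanishing. ∎

**Remark 2.** Suppose a flat projective family has normal toric central fibre, and its other fibres are Fano manifolds embedded by $|-lK|$. After shrinking $C$, the sheaves $\mathcal O(1)$ and $\mathcal O(-lK_{\mathcal X})$ agree away from $X_0$. Since $X_0$ is a prime principal divisor, they agree everywhere. So the family is automatically a toric degeneration in our sense. By [AB], Theorems A and B therefore apply to all smooth Fano spherical varieties, including all flag varieties.

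Put $D_s=\{\vartheta=0\}\subset X_s$. The next lemma adjusts a Kähler potential near a totally real submanifold, as in [DS].

**Lemma 3.** *For small $s\neq0$ there is a Kähler form $\omega\in c_1(X_s)$ for which $L_s$ is Lagrangian, and every disc class $\beta$ satisfies*
$$\mu(\beta)=2\,\beta\cdot D_s=2\,\omega(\beta).$$

*Proof.* Normalize $d^c$ so that $dd^c=\frac i{2\pi}\partial\bar\partial$. Choose $c_m>0$ with $\sum_{m\in E}c_mm=0$, and put
$$\varphi_s=\tfrac1k\log\sum_{m\in E} c_m|f_m|^2.$$
Then $dd^c\varphi_s$ extends to a Kähler form on $X_s$ in the class $c_1$.

The differential $d\varphi_0$ vanishes at every point of $L_0$. Hence
$$d^c\varphi_s|_{L_s}=\tfrac1{2\pi}\sum_i b_i(\arg y,s)\,d\arg y_i,$$
with $b_i=O(s)$ in $C^\infty$. Let $\chi$ be a fixed cutoff function on $U$ that equals $1$ near $L_0$, and put
$$\psi_s=\chi\sum_i b_i(\arg y,s)\log|y_i|^2 .$$
For small $s$, the form $\omega=dd^c(\varphi_s-\psi_s)$ is Kähler. Its primitive $d^c(\varphi_s-\psi_s)$ on $X_s\setminus D_s$ restricts to zero on $L_s$. So $L_s$ is Lagrangian, and the Poincaré–Lelong formula gives $\omega(\beta)=\beta\cdot D_s$.

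By (1), the phase of the volume form $\vartheta^{-1}$ along $L_s$ is nearly constant, hence null-homotopic. This gives $\mu(\beta)=2\beta\cdot D_s$. ∎

## 3. Proof of Theorem A

Let $\mathbb D$ be the closed unit disc, and let $\mathcal H=H^{5/2}(S^1,\mathbb C^n)$. Write $h=h_++h_-$ for the decomposition into Fourier modes $\ge0$ and $<0$. Thus $\mathcal H_+$ is the space of holomorphic maps $\mathbb D\to\mathbb C^n$ of class $W^{3,2}$. Products, exponentials and logarithms of vectors are taken componentwise. Throughout, $s\neq0$ is small.

### 3.1. The basic estimate

Suppose a holomorphic disc $u$ has boundary in $U_s$, and the only zero of $\vartheta\circ u$ is a simple zero at $z=0$. Then all the functions $z^kf_m\circ u$ are holomorphic on $\mathbb D$. The following lemma therefore applies to its boundary.

**Lemma 4.** *Let $\gamma=z^ve^h$ be a loop in $U\cong U_s$, with $v\in\mathbb Z^n$ and $h\in\mathcal H$. Suppose that all the functions $F_m=z^kf_m(\gamma,s)$, $m\in E$, extend holomorphically to $\mathbb D$. Then:*

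*(a) $v\in P$.*

*(b) The zeros of $F_{e_i}$ satisfy $|z|^{2k}\le c_0|s|$, with $c_0$ independent of $\gamma$ and $s$. If $p_i$ is the monic polynomial with these zeros, then $h_-=\big(\log(p_i/z^{k+v_i})\big)_i$.*

*(c) If $v\ne0$, the $F_m$ have no common zero. They define a holomorphic disc $u$ in $X_s$ with boundary $\gamma$, and the only zero of $\vartheta\circ u$ is a simple zero at $0$.*

*Proof.* (a) By (1), $F_m$ has winding number $k+\langle m,v\rangle$ on $S^1$. This must be non-negative for all $m\in E$. Since $kP^\circ$ is the convex hull of $E$, we get $v\in P$.

(b) By (1), we have
$$|F_{e_i}F_{-e_i}-z^{2k}|\le c_0|s|$$
on $S^1$. By the maximum principle this holds on $\mathbb D$, which bounds the zeros.

Write $F_{e_i}=p_ie^{g_i}$ with $g_i$ holomorphic on $\mathbb D$. Then $h_i=\log(p_i/z^{k+v_i})+g_i$, up to a constant. The first summand, with the branch vanishing at infinity, has only negative modes.

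(c) We have $F_0=z^k$, so $0$ is the only possible common zero. Divide the $F_m$ by their largest common factor $z^l$. We obtain a disc $u$ in projective space with boundary $\gamma$. It lies in $X_s$, because the equations of $X_s$ hold along its boundary.

The section $(\vartheta\circ u)^k$ vanishes only at $0$, to order $k-l$. This order is divisible by $k$, so $l=0$ or $l=k$. If $l=k$, then $u$ misses $D_s$ and the functions $f_{\pm e_i}\circ u$ are holomorphic. Their winding numbers $\pm v_i$ are then all non-negative, which forces $v=0$. Hence $l=0$. ∎

A stable disc of area $1$ with boundary on $L_s$ has exactly one nonconstant component, by Lemma 3. If its boundary class is nonzero, that component is a disc. So no bubbling occurs for Maslov index two discs with $v\ne0$. Such a disc meets $D_s$ once, and we can reparametrize it so that this happens at $0$. Lemma 4(a) and Gromov compactness now give $n_v=0$ for $v\notin P$.

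In §§3.2–3.4 we fix $0\ne v\in P\cap\mathbb Z^n$.

### 3.2. A homotopy of boundary conditions

Holomorphic discs of class $W^{3,2}$ in $X_s$, with no boundary condition, form a complex Hilbert manifold. Its tangent space at $u$ consists of the holomorphic sections of $u^*TX_s$ of the same class [Fo, Theorem 1.1].

Let $\mathcal A$ be the space of pairs $(u,h)$ such that:

* $u$ is such a disc, with $u(S^1)\subset U_s$;
* $h\in\mathcal H$, and $y\circ u=z^ve^h$ on $S^1$;
* $\vartheta\circ u$ has exactly one zero $\zeta(u)$, counted with multiplicity.

This is a covering space of an open set of discs, and $h$ and $\zeta$ are holomorphic on it.

Define a bounded real-linear operator $\Lambda:\mathcal H_-\to\mathcal H_+$ by
$$\Lambda h_-=-\overline{h_-}-2i\operatorname{Im}h_-(1).$$
Then $h_-+\Lambda h_-$ is purely imaginary and vanishes at $z=1$. An element of $\mathcal H_+$ with these two properties is zero. Therefore
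$$h_+=\Lambda h_-\iff\operatorname{Re}h=0\ \text{ and }\ h(1)=0. \tag{5}$$
For $\sigma\in[0,1]$, put
$$\Phi_\sigma:\mathcal A\to\mathcal H_+\oplus\mathbb C,\qquad\Phi_\sigma(u,h)=\big(h_+-\sigma\Lambda h_-,\ \zeta(u)\big).$$

The map $\Phi_0$ is holomorphic. By (5), the zeros of $\Phi_1$ are the Maslov index two discs on $L_s$ with boundary class $v$ and with $u(1)=(1,\dots,1)$. The condition $\zeta=0$ picks one parametrization in each orbit of $\operatorname{Aut}(\mathbb D,1)$.

**Lemma 5.** *Each $\Phi_\sigma$ is Fredholm of index zero, and $\{(u,h,\sigma):\Phi_\sigma(u,h)=0\}$ is compact.*

*Proof.* Trivialize $u^*TX_s$ holomorphically, so that the tangent space to $\mathcal A$ becomes $\mathcal H_+$. The derivative of $h$ is then $\xi\mapsto g\xi$, where $g:S^1\to GL_n(\mathbb C)$ is the matrix of $(d\log y_i)_i$ in this frame. Since $\vartheta\circ u$ has one zero, (1) shows that $\det g$ has winding number $-1$.

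The first component of $D\Phi_\sigma$ is
$$T_{g,\sigma}\,\xi=(g\xi)_+-\sigma\Lambda(g\xi)_- .$$
The Toeplitz operator $\xi\mapsto(g\xi)_+$ is Fredholm of complex index $1$. The operator $\xi\mapsto(g\xi)_-$ is compact: it has finite rank when $g$ is a trigonometric polynomial, and these are dense in the algebra $H^{5/2}$. So $T_{g,\sigma}$ has real index $2$, and $D\Phi_\sigma$ has index $0$.

At a zero of $\Phi_\sigma$, Lemma 4(b) gives
$$h_-=\big(\log(p_i/z^{k+v_i})\big)_i,\qquad h=h_-+\sigma\Lambda h_-, \tag{6}$$
with $p$ in the compact subset of $B_v$ where all roots satisfy $|z|^{2k}\le c_0|s|$.

Conversely, take any $p$ in that subset and any $\sigma$, and define $h$ by (6). Each component of $h$ has absolute value at most $1/10$, so $z^ve^h$ is a loop in $U$. The condition that all the $F_m$ extend to $\mathbb D$ is closed in $(p,\sigma)$. When it holds, Lemma 4(c) gives a zero of $\Phi_\sigma$ that depends continuously on $(p,\sigma)$. So the zero set is a continuous image of a compact set. ∎

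Give $\det D\Phi_0$ its complex orientation, and extend this orientation continuously in $\sigma$. An oriented Fredholm section of index zero with compact zero set has a degree, or Euler number. It is the signed count of zeros of a small transverse perturbation. It is invariant under homotopies with compact zero set, and under restriction to the solutions of a transverse part of the equations [CMS]. By Lemma 5,
$$\deg\Phi_0=\deg\Phi_1. \tag{7}$$

### 3.3. The complex end

**Lemma 6.** *There is an isomorphism of analytic spaces $\Phi_0^{-1}(0)\cong Z_v(s)$. This space is finite, and $\deg\Phi_0=\operatorname{length}Z_v(s)$.*

*Proof.* At a zero of $\Phi_0$ we have $h=h_-$. So $F_{e_i}=z^{k+v_i}e^{h_i}$ is holomorphic on $\mathbb D$, and its highest Fourier term is $z^{k+v_i}$. It is therefore a monic polynomial $p_i$. By Lemma 4(b) we have $p\in B_v$, and $p$ satisfies (2). Lemma 4(c) gives the inverse construction.

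Both constructions work for families over a local Artin $\mathbb C$-algebra. Indeed, the absence of a common zero of the $F_m$ is checked at the closed point. The equation $F_0=z^k$ gives $(z-\zeta)^k=z^k$ by uniqueness in Weierstrass preparation, so $k\zeta=0$ and $\zeta=0$. Hence the bijection is an isomorphism of analytic spaces.

By Lemma 5, $Z_v(s)$ is a compact analytic subspace of an open set in an affine space. So it is finite.

Near each zero, the holomorphic implicit function theorem reduces $\Phi_0$ to a holomorphic germ $(\mathbb C^d,0)\to(\mathbb C^d,0)$ with an isolated zero. The local degree of such a germ is the length of its local algebra. ∎

### 3.4. The Lagrangian end

**Lemma 7.** $\deg\Phi_1=n_v$.

*Proof.* Work near $\Phi_1^{-1}(0)$ in the Hilbert manifold of all $W^{3,2}$ maps $u:\mathbb D\to X_s$ with boundary in $U_s$. Consider the system
$$\bar\partial_Ju=0,\qquad h_+-\Lambda h_-=0,\qquad\vartheta(u(0))=0. \tag{8}$$

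For the integrable structure $J_0$, the first equation is transverse, since no boundary condition is imposed. On its solutions, $\vartheta(u(0))$ is a nowhere vanishing holomorphic multiple of $\zeta(u)$. So (8) reduces to $\Phi_1=0$. It is thus a Fredholm problem with compact zero set and Euler number $\deg\Phi_1$.

The second equation is also transverse. By (5), it imposes the Lagrangian boundary condition and the point constraint. Solve it first, and then perturb $J_0$ to a generic compatible $J$. Since there is no bubbling, all the $J$-holomorphic discs counted by $n_v$ are close to $\Phi_1^{-1}(0)$ after reparametrization. The third equation cuts each of their $\operatorname{Aut}(\mathbb D,1)$-orbits once and transversally, always with the same sign. So the Euler number and $n_v$ count the same discs, and it remains to compare the orientations.

Let $\mathcal G$ be the space of $H^{5/2}$ loops $g$ in $GL_n(\mathbb C)$ whose determinant has winding number $-1$. It is connected, because $\det$ induces an isomorphism $\pi_1GL_n(\mathbb C)\cong\mathbb Z$.

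By (5), $\det T_{g,1}$ is identified, continuously in $g$, with the determinant line of the Riemann–Hilbert problem
$$\bar\partial\xi=0,\qquad\xi(z)\in g(z)^{-1}(i\mathbb R^n)\ \text{ for }|z|=1,\qquad\xi(1)=0 .$$
This line bundle over $\mathcal G$ has two continuous orientations.

* The first is transported from the complex operator $T_{g,0}$. It is the one used in $\deg\Phi_1$.
* The second is defined by the framing $g^{-1}(ie_1),\dots,g^{-1}(ie_n)$ of the boundary condition [FOOO, §8.1]. When $g$ comes from a disc, this framing is the invariant framing of $L_s$. So this orientation is the one used in $n_v$.

Since $\mathcal G$ is connected, the two orientations differ by a constant sign. Hence $n_v=\epsilon_n\deg\Phi_1$, where $\epsilon_n=\pm1$ depends only on $n$, and not on $\mathcal X$ or $v$.

Apply this to the constant family $\mathbb P^n$ and a vertex $v$. There $n_v=1$, while $\deg\Phi_1\ge0$ by (7) and Lemma 6. Thus $\epsilon_n=1$. ∎

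Lemmas 6 and 7, together with (7), give $n_v=\operatorname{length}Z_v(s)$ for $v\ne0$.

### 3.5. The constant term

We first show that no holomorphic sphere of Chern number $1$ meets $L_s$. Such a sphere $u$ meets $D_s$ exactly once. Parametrize it so that $u(\infty)\in D_s$ and $u(0)\in L_s$. Then the functions $f_{\pm e_i}\circ u$ are polynomials of degree at most $k$. Rescale the coordinate so that $\mathbb D$ is the largest disc centred at $0$ that maps into
$$\{\max_i|\log|y_i||\le\tfrac12\}\subset U_s.$$

Suppose such spheres exist for a sequence $s\to0$. The polynomials are bounded on $\mathbb D$, so a subsequence converges. By (1), the limits of $f_{e_i}\circ u$ and $f_{-e_i}\circ u$ have product $1$, so they are constant. But $\max_i|\log|y_i\circ u||$ takes both values $0$ and $\frac12$ on $\mathbb D$. This is a contradiction.

By Gromov compactness, there are no such $J$-holomorphic spheres for $J$ near $J_0$. So for generic $J$ near $J_0$, the unparametrized Maslov index two discs with boundary class $0$ form a closed manifold $\mathcal M_0$ of dimension $n-1$. Adding a boundary marked point gives a circle bundle $\mathcal M_1\to\mathcal M_0$, and $n_0$ is the degree of $\mathrm{ev}:\mathcal M_1\to L_s$.

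Each class in $\mathrm{ev}^*H^1(L_s;\mathbb R)$ vanishes on the fibres, so it is pulled back from $\mathcal M_0$. A product of $n$ such classes is therefore zero. Since $L_s$ is a torus, this gives $n_0=0$.

### 3.6. The vertices

Let $v$ be a vertex of $P$. The disc $u_0(z)=z^v$ lies in a smooth chart $\mathbb C\times(\mathbb C^*)^{n-1}$ of $X_0$, along which $\pi$ is a submersion. In a lattice basis beginning with $v$, we have $g=\operatorname{diag}(z^{-1},1,\dots,1)$. So $T_{g,0}$ is surjective. Its kernel is spanned by the constant vector $(1,0,\dots,0)$, on which $d\zeta\neq0$.

By the implicit function theorem, for small $s$ the map $\Phi_0$ has exactly one zero near $u_0$, and this zero is nondegenerate.

By Lemma 4(b), any sequence of zeros with $s\to0$ satisfies $F_m\to z^{k+\langle m,v\rangle}$. These limits have no common zero, because $v\in\partial P$. So the sequence converges to $u_0$. Hence $n_v=1$, and Theorem A is proved. ∎

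## 4. Proof of Theorem B

We use Galkin's conifold point argument [Ga]. By Theorem A, the function
$$\xi\mapsto W_L(e^\xi)=\sum_v n_ve^{\langle\xi,v\rangle}$$
on $\mathbb R^n$ is a positive combination of exponentials. The convex hull of the exponents is $P$, which contains $0$ in its interior. So the function is proper and has positive definite Hessian. Its minimum is a nondegenerate critical point $\rho_1$ of $W_L$, with value $T>0$.

Since $X$ is simply connected and $r$ divides $c_1(X)$, the class $\mu/2$ descends to a homomorphism $\nu:H_1(L)\to\mathbb Z/r$. It equals $1$ on every exponent of $W_L$. Thus $W_L(\lambda^\nu\rho)=\lambda W_L(\rho)$ for every local system $\rho$. So $\rho_\lambda=\lambda^\nu\rho_1$ is a nondegenerate critical point with value $\lambda T$.

We now apply a theorem of J. Smith [Sm, Theorem A and §3.1], which builds on work of Sanda [Sa1]:

> If $\rho$ is an isolated critical point of the potential of a monotone torus $L\subset X$, then the local Jacobian ring of $W_L$ at $\rho$ is a direct factor of $QH^*(X)$, and $(L,\rho)$ split-generates the corresponding summand of the monotone Fukaya category.

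In our case the local Jacobian ring is $\mathbb C$. By the theorem of Auroux, Kontsevich and Seidel (see [Sh, §2]), $c_1$ acts on it by the critical value. The Floer cohomology of $(L,\rho_\lambda)$ is nonzero, so $L$ is non-displaceable. ∎

## 5. Proof of Theorem C

**Lemma 8.** *Let $A$ and $B$ be normal affine toric varieties. Let $f$ be a character that is regular on $A$. Let $g$ be a character that is regular on $B$ and has a nonempty reduced divisor. Then the scheme $V=\{f=g\}\subset A\times B$ is a normal toric variety.*

*Proof.* The scheme $V$ is Cohen–Macaulay, being a hypersurface in a toric variety. The character $g$ is primitive, so $\{g\ne0\}\cong\mathbb C^*\times g^{-1}(1)$. The map $g:B\to\mathbb C$ is flat with reduced fibres, and hence so is $V\to A$.

The part of $V$ over $\{f\neq0\}$ is therefore dense. It is isomorphic to $\{f\ne0\}\times g^{-1}(1)$, which is irreducible and normal.

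A generic point of $V\cap\{f=0\}$ lies over a codimension one point of $A$, and is a generic point of its reduced fibre. So $V$ is regular there. By Serre's criterion $V$ is normal. Its dense torus is the kernel of the primitive character $g/f$. ∎

### 5.1. The degeneration

Let $\mathcal V\subset\mathbb C^I\times\mathbb A^1$ be defined by
$$\Pi_j-x^{a_j}+s\,(Q_j-\Pi_j+x^{a_j})=0\qquad(1\le j\le c), \tag{9}$$
and put $\mathcal X=\mathcal V/\!/_\kappa G$. This is projective over $\mathbb A^1$, and $X_1=X$.

By Lemma 8 and induction, $V_0$ is a normal toric complete intersection with torus $\widehat T$. So the family is flat near $s=0$, and $X_0$ is normal and toric. On $V_0$, the condition $\Pi_0\ne0$ forces every $x_i$ to be nonzero. Hence the open orbit of $X_0$ is $\{\Pi_0\ne0\}=\widehat T/G$.

The semistable points where freeness or transversality fails form a closed invariant set. Its image in $\mathbb A^1$ is closed and misses $1$. Remove the nonzero points of this finite image from the base.

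Adjunction identifies $-K_{\mathcal X}$ with the sheaf of functions of weight $\kappa$, on the union of the smooth fibres and the open orbit. The complement of this union has codimension at least two. So $\mathcal X$ is a toric degeneration.

Put $b_j=\Pi_j/x^{a_j}$. On the open orbit, the inverse of the anticanonical section $\Pi_0$ is induced by the residue of
$$\frac{\bigwedge_i d\log x_i}{\prod_j(1-b_j^{-1})},$$
which is $\widehat T$-invariant. After scaling the identification, we may therefore take $\vartheta=\Pi_0$. For sufficiently divisible $k$, we may also take all the $\theta_m$ to be monomials in $x$. Then $y_1,\dots,y_n$ are $G$-invariant Laurent monomials.

Choose further Laurent monomials $y_{n+1},\dots,y_{n'}$ so that $y_1,\dots,y_{n'}$ restrict to a basis of the characters of $\widehat T$. Then $y_{n+1},\dots,y_{n'}$ restrict to a basis of the characters of $G$. Also, the $y_i$ and the $b_j$ together form a basis of the characters of $(\mathbb C^*)^I$. Let
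$$\tau:(\mathbb C^*)^c\to(\mathbb C^*)^I$$
be the homomorphism with $y_i\circ\tau=1$ for all $i\le n'$ and with $(b_1,\dots,b_c)\circ\tau=\mathrm{id}$.

### 5.2. A local multiplicity

Fix an admissible $w$, and consider maps
$$x(z)=q(z)\,\tau(e^{\eta(z)}). \tag{10}$$
Here $q=(q_i)_{i\in I}$ is a tuple of monic polynomials of degrees $w_i$, with $q_i=z^{w_i}$ for $i\in S_0$. The map $\eta:\mathbb D\to\mathbb C^c$ is holomorphic of class $W^{3,2}$.

Substitute (10) into (9), and divide the $j$-th equation by the unit $\tau(e^\eta)^{a_j}$. Near $(q,\eta)=(z^w,0)$ this gives a holomorphic family of maps
$$\Psi^w_s(q,\eta)=\Big(e^{\eta_j}\prod_{i\in S_j}q_i-q^{a_j}+O(s)\Big)_{1\le j\le c}.$$

At $(z^w,0)$, the derivative of $\Psi_0^w$ in $\eta$ multiplies the $j$-th component by $z^{|w|_j}$. It has index $-\sum_{j\ge1}|w|_j$. The tuple $q$ depends on $\sum_{j\ge1}|w|_j$ parameters. So $\Psi_s^w$ is Fredholm of index zero.

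By uniqueness in Weierstrass preparation, the zero scheme of $\Psi_0^w$ is
$$\eta=0,\qquad\prod_{i\in S_j}q_i=q^{a_j}\quad(1\le j\le c).$$
The right side of the $j$-th equation involves only earlier blocks. Multiplication of monic polynomials of degrees $(w_i)_{i\in S_j}$ is a finite flat map of degree $|w|_j!/\prod_{i\in S_j}w_i!$. By induction on $j$, the zero scheme is supported at $(z^w,0)$ and has length
$$\frac{|w|_1!\cdots|w|_c!}{\prod_iw_i!}. \tag{11}$$
By conservation of number, for small $s$ the zeros of $\Psi^w_s$ near $(z^w,0)$ also have total length (11).

### 5.3. Comparison with $Z_v(s)$

Let $v\ne0$, and let $s\ne0$ be small. By Theorem A, it remains to show that $Z_v(s)$ is the disjoint union of these local zero schemes, taken over the admissible $w$ with $\bar w=v$.

*From a zero of $\Psi_s^w$ to a point of $Z_v(s)$.* The boundary of the map (10) projects to $U_s$. Since $\Pi_0(x(z))$ is $z$ times a unit, all the functions $z^kf_m(x(z))$ are holomorphic on $\mathbb D$. Moreover,
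$$z^ky_i(x(z))=z^ky_i(q(z))$$
is a ratio of monic polynomials with small roots. It has no poles in $\mathbb D$, so it is a monic polynomial. We obtain a point of $Z_v(s)$.

By Lemma 4(c), the $\theta_m(x(z))$ have no common zero. So $x$ takes values in $\Omega$, and is a lift of the corresponding disc in $X_s$.

*From a point of $Z_v(s)$ to a zero of some $\Psi^w_s$.* Lift the corresponding disc to a map $x:\mathbb D\to V_s\cap\Omega$. This is possible because principal $G$-bundles on a disc are trivial.

Over $U_s$, all the $x_i$ are nonzero and $b_j=1+O(s)$. So the winding numbers $w_i$ of the $x_i$ form an admissible vector with $\bar w=v$. Factor $x=q\,\gamma$, where $q_i$ is the monic polynomial with the same zeros as $x_i$, and $\gamma:\mathbb D\to(\mathbb C^*)^I$.

The condition $\zeta=0$ says that $q_i=z^{w_i}$ for $i\in S_0$. The condition $h_+=0$ says that $y_i(\gamma)=1$ for $i\le n$. There is a unique change of lift, by a holomorphic map $\mathbb D\to G$, after which $y_i(\gamma)=1$ for all $i\le n'$. Then $\gamma=\tau(b(\gamma))$.

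We must check that this solution is near $(z^w,0)$. By the Nullstellensatz on $V_0$, there is an identity on $\mathcal V$ of the form
$$\Pi_0^l=A\prod_{i\in I}x_i+sB,$$
in which both terms on the right have weight $l\kappa$. Consider the function
$$z^l\cdot\frac{A\prod_i x_i}{\Pi_0^l}\big(x(z)\big).$$
It is holomorphic on $\mathbb D$ and vanishes at the roots of the $q_i$. It equals $z^l+O(s)$ on $S^1$, and hence on $\mathbb D$. So $q\to z^w$ as $s\to0$, uniformly over $Z_v(s)$.

It follows that $b_j(\gamma)=b_j(x)/b_j(q)\to1$ in $C^\infty(S^1)$. Thus $\eta=\log b(\gamma)\to0$, as required.

The two constructions are mutually inverse. They use only Weierstrass preparation and triviality of $G$-bundles on the disc, so they also work over local Artin algebras. Hence they preserve lengths. ∎

## 6. Proof of Theorem D

Let $X\subset\mathbb P^{n+c}$ have degrees $d_1\ge\dots\ge d_c\ge2$, where $c=0$ is allowed. Put $r=n+c+1-\sum d_j$.

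### 6.1. Generation

We use the known spectrum of $c_1\star$ on the even cohomology of $X$: the numbers (4) are simple eigenvalues, and the only other possible eigenvalue is $-\delta\le0$. See [Gi, Ke], and [HKLY] for surfaces.

Let $L$ come from any toric degeneration of smooth complete intersections of this multidegree. The eigenvalue $T$ in Theorem B is positive. So the numbers $\lambda T$ are exactly the numbers (4). These eigenvalues are simple, so the idempotents in Theorem B are those of the small components. Thus $L$ split-generates every small component.

The Newton polytope of $W_L$, up to $GL_n(\mathbb Z)$, is a symplectic invariant of $(X,L)$. By Theorem A it is $P$, and it determines $X_0$. So it suffices to construct toric degenerations for which the Cartier index of $K_{X_0}$ is unbounded.

We start from Markov-type degenerations of surfaces. Their use in distinguishing tori goes back to Galkin–Usnich and Vianna; see [GM, Vi].

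### 6.2. Surfaces

Consider the weighted projective planes
$$\mathbb P(m_1^2,m_2^2,m_3^2),\qquad m_1^2+m_2^2+m_3^2=3m_1m_2m_3,$$
$$\mathbb P(m_1^2,m_2^2,2m_3^2),\qquad m_1^2+m_2^2+2m_3^2=4m_1m_2m_3.$$
Each equation has infinitely many pairwise coprime solutions, obtained from $(1,1,1)$ by mutation. For the second equation all the $m_i$ are odd. The local indices of the canonical class at the three fixed points are $m_1,m_2,m_3$. By [HP, Theorem 4.1 and Proposition 3.1], these surfaces have $\mathbb Q$-Gorenstein smoothings to del Pezzo surfaces of degree $9$ and $8$ respectively.

The first smoothing is $\mathbb P^2$. In the second case, the odd multiple $-m_1m_2m_3K$ is twice the line bundle $\mathcal O(2m_1^2m_2^2m_3^2)$. This bundle deforms, because $H^2(\mathcal O)=0$. So the smoothing has even canonical class, and is the quadric $\mathbb P^1\times\mathbb P^1$.

Let $\mathcal S\to C$ be one of these families, with central fibre $\Sigma_0$. Put $r_0=3$ in the *plane* case and $r_0=2$ in the *quadric* case. After a finite base change and shrinking, the hyperplane class extends to a Weil divisor $H$ with $r_0H\sim-K_{\mathcal S}$. Put
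$$R=\bigoplus_{j\ge0}H^0(\mathcal S,jH).$$

This algebra is finitely generated and flat over $C$. Its fibres at $s\neq0$ are the homogeneous coordinate rings of the plane or the quadric. By Lemma 1, its central fibre is the normal toric ring
$$\bar R=\bigoplus_{j\geq0} H^0(\Sigma_0,jH|_{\Sigma_0}).$$

Choose $\ell\in R_1$ lifting a character. Choose $\vartheta_\Sigma\in R_{r_0}$ lifting the toric anticanonical section. The divisor of that section on $\operatorname{Spec}\bar R$ is reduced, since this cone is a $\mathbb C^*$-bundle over the smooth locus of $\Sigma_0$ outside a set of codimension two.

### 6.3. Higher dimensions

We form a graded algebra $R'$ from $R$ by adjoining variables of degree one and imposing relations. To *add a block of degree $d$ over $f$* means to adjoin $d$ new variables and set their product equal to $f^d$.

1. If $r\ge3$, use the plane. Adjoin $r-3$ free variables, and add blocks of degrees $d_1,\dots,d_c$ over $\ell$.
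2. If $r\le2$ and $d_1\ge3$, use the plane. Adjoin $x_0,\dots,x_{r-1}$ and $u_1,\dots,u_{d_1-3}$, and impose $\vartheta_\Sigma u_1\cdots u_{d_1-3}=x_0^{d_1}$. Add blocks of degrees $d_2,\dots,d_c$ over $x_0$.
3. If $r=2$ and all $d_j=2$, use the quadric. Add $c-1$ blocks of degree $2$ over $\ell$.
4. If $r=1$ and all $d_j=2$, use the quadric. Adjoin $x_0$ and impose $\vartheta_\Sigma=x_0^2$. Add $c-2$ blocks of degree $2$ over $x_0$.

Since $n\ge2$, these cases cover all possibilities, with $c\ge1$ in case 3 and $c\ge2$ in case 4.

By Lemma 8, the central fibre $\bar R'=R'/sR'$ is a normal toric ring, and the relations form a regular sequence on it. So after shrinking $C$, the algebra $R'$ is flat with normal fibres. Put $\mathcal Y=\operatorname{Proj}R'$. Its central fibre $Y_0$ is normal and toric. Its other fibres are complete intersections in $\mathbb P^{n+c}$ of degrees $d_1,\dots,d_c$, possibly singular.

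By adjunction, after shrinking $C$ the reflexive sheaves $\mathcal O(jr)$ and $\mathcal O(-jK_{\mathcal Y})$ agree away from $Y_0$. As $Y_0$ is a prime principal divisor, they agree everywhere. So $-K_{\mathcal Y}$ is $\mathbb Q$-Cartier and relatively ample. Normality of $R'$ and Lemma 1 then give
$$\bar R'_{jr}=H^0(Y_0,-jK_{Y_0})\qquad(j\geq0). \tag{12}$$

**The index of $K_{Y_0}$ is unbounded.** Take a fixed point of $\Sigma_0$ at which the canonical class has index $m>3$. The local Cartier index $\iota$ of $H|_{\Sigma_0}$ there is a multiple of $m$. Let $\xi\in\operatorname{Spec}\bar R$ be a point over this fixed point, other than the vertex. Its stabilizer under the grading action of $\mathbb C^*$ has order $\iota$.

Both $\ell$ and $\vartheta_\Sigma$ vanish at $\xi$, since their degrees are less than $\iota$. Setting all the new variables to zero therefore gives a point $\xi'\in\operatorname{Spec}\bar R'$, other than the vertex, with the same stabilizer.

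Suppose $-jK_{Y_0}$ is Cartier, with $j>0$. It is ample on a toric variety, so it is globally generated. By (12), some element of degree $jr$ is nonzero at $\xi'$. Hence $\iota$ divides $jr$, and $j\ge m/r$. Since $m$ can be arbitrarily large, the index is unbounded.

**Smoothing $Y_0$.** Embed $\mathcal Y$ by $|\mathcal O(lr)|$, with $l$ sufficiently large and divisible. Each $Y_s$ with $s\ne0$ is a limit of smooth complete intersections of the same multidegree, embedded by $|-lK|$. So the Hilbert point of $Y_0$ lies in the closure of the constructible set of Hilbert points of such smooth varieties.

Choose a smooth pointed curve mapping to this closure, with its base point going to $[Y_0]$ and all other points going into the constructible set. By Remark 2, the resulting family is a toric degeneration with central fibre $Y_0$. Its smooth fibres are symplectomorphic to $X$. Together with §6.1, this proves Theorem D. ∎

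## References

[AB] V. Alexeev, M. Brion, *Toric degenerations of spherical varieties*, Selecta Math. 10 (2004).

[CHW] S. Chanda, A. Hirschi, L. Wang, *Infinitely many monotone Lagrangian tori in higher projective spaces*, arXiv:2307.06934.

[Cho] C.-H. Cho, *Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus*, IMRN (2004).

[CKKP] Y. Cho, M. Kim, Y. Kim, E. Park, *Cluster algebras and monotone Lagrangian tori*, arXiv:2401.00252.

[CMS] K. Cieliebak, I. Mundet i Riera, D. Salamon, *Equivariant moduli problems, branched manifolds, and the Euler class*, Topology 42 (2003).

[Dr] V. Drinfeld, *On the Grinberg–Kazhdan formal arc theorem*, arXiv:math/0203263.

[DS] J. Duval, N. Sibony, *Polynomial convexity, rational convexity, and currents*, Duke Math. J. 79 (1995).

[DTVW] L. Diogo, D. Tonkonog, R. Vianna, W. Wu, *An open-string quantum Lefschetz formula: monotone case*, arXiv:2612.15246.

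[E1] M. El Alami, *SYZ for index 1 Fano hypersurfaces in projective space*, arXiv:2110.10728.

[E2] M. El Alami, *An open GW-formula for Lagrangians in Fano varieties*, arXiv:2305.02102.

[Fo] F. Forstnerič, *Manifolds of holomorphic mappings from strongly pseudoconvex domains*, Asian J. Math. 11 (2007).

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.

[Ga] S. Galkin, *The conifold point*, arXiv:1404.7388.

[Gi] A. Givental, *Equivariant Gromov–Witten invariants*, IMRN (1996).

[GM] S. Galkin, G. Mikhalkin, *Singular symplectic spaces and holomorphic membranes*, arXiv:2203.10043.

[HKLY] J. Hu, H.-Z. Ke, C. Li, T. Yang, *Gamma conjecture I for del Pezzo surfaces*, Adv. Math. 386 (2021).

[HP] P. Hacking, Y. Prokhorov, *Smoothable del Pezzo surfaces with quotient singularities*, Compos. Math. 146 (2010).

[Ke] H.-Z. Ke, *On Conjecture $\mathcal O$ for projective complete intersections*, arXiv:1809.10869.

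[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[NNU] T. Nishinou, Y. Nohara, K. Ueda, *Potential functions via toric degenerations*, arXiv:0812.0066.

[Pr] V. Przyjalkowski, *Hori–Vafa mirror models for complete intersections in weighted projective spaces and weak Landau–Ginzburg models*, Cent. Eur. J. Math. 9 (2011).

[PT] J. Pascaleff, D. Tonkonog, *The wall-crossing formula and Lagrangian mutations*, Adv. Math. 361 (2020).

[Sa1] F. Sanda, *Computation of quantum cohomology from Fukaya categories*, arXiv:1712.03924.

[Sa2] F. Sanda, *Mirror symmetry of Fano manifolds via toric degenerations*, lecture slides, August 2022.

[Sh] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, arXiv:1306.4143.

[Sm] J. Smith, *Quantum cohomology and Fukaya summands from monotone Lagrangian tori*, arXiv:2409.07922.

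[Vi] R. Vianna, *Infinitely many monotone Lagrangian tori in del Pezzo surfaces*, Selecta Math. 23 (2017).

[VW] S. Venugopalan, C. Woodward, *Tropical disk potentials for almost toric manifolds*, arXiv:2604.03161.
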